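\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eop}{\hfill $\Box$ \par\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Bir}{\mathrm{Bir}}
\title{\bf Cremona Transformations as Specializations \\ of Rational Surface Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The purpose of this paper is to show that every birational self-map of the
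complex projective plane is a specialization of an algebraic family of rational
surface automorphisms with positive entropy. Finitely many maps can be treated
on one family of surfaces, and a single Weyl group element suffices for all maps
of a given degree. In particular, the automorphisms with positive entropy are
dense in the Cremona group. The same construction lifts Cremona transformations
from positive characteristic to automorphisms in characteristic zero, and
realizes every finite jet at a fixed point.
\end{abstract}

\section{Introduction} \label{sec:intro}

This paper is concerned with the position of rational surface automorphisms
inside the Cremona group $\Bir(\PP^2)$. By a theorem of Cantat \cite{C}, a compact
complex surface carrying an automorphism with positive entropy is bimeromorphic
to a torus, a K3 surface, an Enriques surface or the plane. In the last case,
examples were found by Bedford and Kim \cite{BK1}, McMullen \cite{M} and Diller
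\cite{D} among quadratic maps, and by Uehara \cite{U} among compositions of
quadratic maps preserving a cuspidal cubic. Continuous families were constructed
by Bedford and Kim \cite{BK2}, D\'eserti and Grivaux \cite{DG} and Blanc \cite{B2}.
In these works one starts from birational maps of a special form. Our aim is
to start from an arbitrary birational map.

We say that $f \in \Bir(\PP^2)$ is {\sl regularizable} if there is a blowup
$\pi : X \to \PP^2$ of $N$ points, possibly infinitely near, such that
$F=\pi^{-1} \circ f \circ \pi$ is an automorphism. The classes of a line and of the
exceptional divisors identify $\Pic(X)$ with the Lorentz lattice $\ZZ^{1,N}$, and
$F^*$ then becomes an element $w$ of the Weyl group $W_N$ (see \cite{N,M}). In this
situation $f$ is said to {\sl realize} $w$. The spectral radius $\lambda(F)$ of $F^*$
is the dynamical degree of $f$, and over $\CC$ the topological entropy of $F$ is
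$\log \lambda(F)$ (see \cite{G,Y}).

On the level of entropy values, automorphisms are known to be plentiful. Uehara
\cite{U} shows that every spectral radius of an element of $W_N$ occurs, and Blanc
and Cantat \cite{BC} show that the Pisot numbers among the dynamical degrees of
Cremona transformations are limits of the Salem numbers among them. On the level
of maps, however, automorphisms look exceptional. The orbit of every base point of
$f^{-1}$ has to end at a base point of $f$, and a very general linear perturbation of
a nonlinear map is never regularizable (see \cite{CDX}). It is thus natural to ask
which birational maps are limits of automorphisms. Our first result says that all
of them are.

By an {\sl algebraic family} $(f_\ep)_{\ep \in T}$ over a smooth irreducible curve $T$,
we mean a family given by three forms of the same degree, with coefficients regular
on $T$, which for every $\ep \in T$ define a birational map after their common factor
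is removed.

\begin{theorem} \label{thm:main1}
For any $f_1,\dots,f_m \in \Bir(\PP^2_{\CC})$, there are a Zariski open neighbourhood
$T \subset \CC$ of $0$ and algebraic families $(f_{i,\ep})_{\ep \in T}$ with the following
properties.
\begin{enumerate}
\item $f_{i,0}=f_i$ for $i=1,\dots,m$.
\item For each $\ep \in T \setminus \{0\}$, there is a blowup $X_\ep \to \PP^2$ which lifts
all of $f_{1,\ep},\dots,f_{m,\ep}$ to automorphisms of $X_\ep$ with positive entropy.
\end{enumerate}
\end{theorem}

Thus every finitely generated subgroup of the Cremona group is a specialization of
a group of automorphisms. Recall that $\Bir(\PP^2_\CC)$ has a Zariski topology and a
finer Euclidean topology, and that algebraic families are continuous for both
(see Blanc and Furter \cite{BF}).

\begin{corollary} \label{cor:dense}
The maps that lift to automorphisms with positive entropy are dense in
$\Bir(\PP^2_\CC)$, for the Zariski topology and for the Euclidean topology.
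\end{corollary}

The action on cohomology can be chosen to depend only on the degree of the limit.

\begin{theorem} \label{thm:main2}
For every $e \ge 1$ there are $N$ and $w \in W_N$, with spectral radius greater than one,
such that the following holds. Each $f \in \Bir(\PP^2_\CC)$ of degree at most $e$ is a
member of an algebraic family all of whose other members realize $w$.
\end{theorem}

Theorem \ref{thm:main1} will be deduced from a statement over a discrete valuation
ring (see Theorem \ref{thm:dvr}), which has the following arithmetic case.

\begin{theorem} \label{thm:main3}
Let $p \neq 2,5$ be a prime. Any finite set of birational self-maps of the plane over
$\overline{\mathbb{F}}_p$ is the reduction of a set of birational maps over a number field
which lift, on a common blowup, to automorphisms with positive entropy.
\end{theorem}

Finally, up to any finite order the approximation can be made exact.

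\begin{theorem} \label{thm:main4}
Let $g : (\CC^2,0) \to (\CC^2,0)$ be a germ of a biholomorphism and let $r \ge 1$. Then
there is a birational map $f$, holomorphic at $0$ and with the same $r$-jet as $g$,
which lifts to an automorphism with positive entropy on a blowup of points away
from $0$.
\end{theorem}

Rational surface automorphisms with Siegel disks were found in \cite{M,BK3}. By
Siegel's linearization theorem in several variables \cite{Z}, Theorem \ref{thm:main4}
produces a Siegel disk for every Diophantine pair of multipliers of modulus one.

In Theorem \ref{thm:main1} the degree of $f_{i,\ep}$ is in general greater than that of
$f_i$, and this cannot be avoided (see Remark \ref{rem:jump}). We do not decide
whether the regularizable maps of a fixed degree are Zariski dense among all maps
of that degree.

Our automorphisms are words in two maps of finite order. The first one is a fixed
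map $h$ which is the identity on the curve $x=y^5$. The second one is a de
Jonqui\`eres involution $\sigma$ preserving the lines $x=\mathrm{const}$, whose base points
are required to lie on this curve. Then $h$ and $\sigma$ become automorphisms of
one surface. The main point is that the requirement leaves $\sigma$ completely
flexible. Indeed, a general map of five points to $\PP^1$ extends to a unique rational
function of degree two, and the deck involutions of these functions provide a
rational parametrization of the allowed $\sigma$ by polynomials in $x$. By weak
approximation, $\sigma$ can then be prescribed independently near any finite number of
fibers. We do so along a periodic orbit of $h \circ \sigma$, in such a way that the rescaled
return map tends to a given Cremona transformation.

Two ideas come from earlier work. Placing base points on a pointwise fixed curve in
order to obtain automorphisms is due to Blanc \cite{B1,B2}, who uses involutions
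fixing a common cubic, and Lesieutre \cite{L} uses involutions with different fixed
curves. Obtaining a prescribed map as a limit of rescaled iterates, through a
factorization into H\'enon-like maps, goes back to Turaev \cite{T} in smooth dynamics.

The paper is arranged in the following way. Section \ref{sec:pre} collects
preliminary facts. The automorphisms are constructed in Section \ref{sec:const}, and
their rescaled return maps are computed in Section \ref{sec:red}. Theorems
\ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3} are proved in Section \ref{sec:spec},
and Theorem \ref{thm:main4} in Section \ref{sec:jet}.

\section{Preliminary} \label{sec:pre}

In this section, we fix the meaning of reduction and recall some standard facts.
Let $R$ be a discrete valuation ring with uniformizer $\ep$, fraction field $K$ and
residue field $k$. We always assume that
\begin{equation} \label{eqn:hyp}
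\begin{array}{l}
k \text{ is algebraically closed, } \mathrm{char}\, k \neq 2,5, \text{ and} \\
R \text{ either is henselian or contains } k \text{ as a coefficient field.}
\end{array}
\end{equation}

The {\sl Gauss valuation} $\val$ on $K(\xi,\eta)$ assigns to a polynomial the minimum of
the valuations of its coefficients. Its valuation ring $\mathcal{O}$ has residue field
$k(\xi,\eta)$. We say that a birational map $F=(F_1,F_2)$ over $K$ {\sl reduces to} a
birational map $f=(f_1,f_2)$ over $k$ if $F_1,F_2$ belong to $\mathcal{O}$ and have residues
$f_1,f_2$. In this case, if $F$ is written as a triple of forms over $R$ not all
divisible by $\ep$, then the triple of residues defines $f$.

\begin{lemma} \label{lem:comp}
Reduction is compatible with composition and with inversion.
\end{lemma}
{\it Proof}.
Let $F$ reduce to $f$. If $P \in R[\xi,\eta]$ has a nonzero residue $\overline{P}$, then $P \circ F$ has
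the residue $\overline{P} \circ f$, which is nonzero as $f$ is dominant. Hence the field
automorphism $F^*$ preserves $\val$ and induces $f^*$ on the residue field. Both
assertions follow.
\eop

A birational map over $k$ is called {\sl elementary} if it has the form
\begin{equation} \label{eqn:elem}
(\xi,\eta) \mapsto \big(a(\xi)\, \eta+b(\xi),\, \xi \big), \qquad a \in k(\xi)^\times, \quad b \in k(\xi).
\end{equation}
The simplest one is the swap $(\xi,\eta) \mapsto (\eta,\xi)$.

\begin{lemma} \label{lem:gen}
Each $f \in \Bir(\PP^2_k)$ is a composition of exactly $n$ elementary maps, for every
sufficiently large $n$.
\end{lemma}
{\it Proof}.
The semigroup $S$ generated by the elementary maps is generated by the swap and the
group of maps $(\xi,a(\xi)\eta+b(\xi))$, so it is a group. It contains the affine group. It also
contains $(\xi,\xi\eta)$, and hence all monomial birational maps. The affine group and
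$(1/\xi,\eta/\xi)$ generate $\mathrm{PGL}_3(k)$. Since $(1/\xi,1/\eta) \in S$, the Noether--Castelnuovo
theorem (see \cite{A}) gives $S=\Bir(\PP^2_k)$. Finally, the swap has order two and the
elementary map $(-\eta-\xi,\xi)$ has order three, so the length of a factorization can be
increased by any integer greater than one.
\eop

\begin{lemma} \label{lem:lift}
Let $P$ be a point of a smooth surface, with maximal ideal $\mathfrak{m}$, and let $g$ be a
local automorphism at $P$ congruent to the identity modulo $\mathfrak{m}^M$. Then $g$ lifts
to any composition of fewer than $M$ blowups over $P$, and the lift preserves each
exceptional curve.
\end{lemma}
{\it Proof}.
Suppose that $g \equiv \mathrm{id}$ modulo $\mathfrak{m}^j$ with $j \ge 2$. In a chart $(x,y/x)$ of the
blowup of $P$, the lift is congruent to the identity modulo $x^{j-1}$, and similarly in
the other chart. So it fixes every point of the exceptional curve and is congruent
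to the identity modulo the $(j-1)$-th power of its maximal ideal. The lemma follows
by induction.
\eop

We will also use the {\sl weak approximation theorem} \cite{AW}. If
$\nu_1,\dots,\nu_s$ are pairwise inequivalent discrete valuations of a field, then for any
elements $u_1,\dots,u_s$ and any integer $c$, there is an element $u$ with
$\nu_i(u-u_i) \ge c$ for all $i$.

\section{Construction of Rational Surface Automorphisms} \label{sec:const}

In this section, we construct a pair of automorphisms depending on four
polynomials in one variable. Let $K$ be an infinite field of characteristic different
from $2$ and $5$, containing a primitive $\ell$-th root of unity $\zeta$ with $\ell \ge 3$ odd.
Surfaces and their points are taken over the algebraic closure $\overline{K}$.

Put $\gamma:=(1-\zeta)/(1+\zeta)$, so that $\gamma \neq 0,\pm 1$. On $Y:=\PP^1 \times \PP^1$ we consider
\begin{equation} \label{eqn:h}
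h(x,y):=\big(h_1(x,y),y\big):=\Big( y^5\, \frac{x+\gamma y^5}{\gamma x+y^5},\, y \Big),
\qquad \iota(x,y):=(x,-y).
\end{equation}
In the coordinates $u=(x-y^5)/(x+y^5)$ and $y$, these maps are $(\zeta u,y)$ and $(1/u,-y)$.
Hence they generate a finite group $G$, the map $h$ has order $\ell$, and $h$ is the identity
on the curve
\[
D:=\{(x,y) \, | \, x=y^5,\ 0 \neq x \neq \infty \}.
\]
Each nontrivial power of $h$ has the form (\ref{eqn:h}) with another $\gamma \neq 0,\pm 1$, and
its indeterminacy points on $Y$ are exactly $(0,0)$ and $(\infty,\infty)$.

Let $X_0$ be the minimal resolution of the closure of $\{(g(z))_{g \in G}\}$ in $Y^G$. Then
$G$ acts on $X_0$ by automorphisms, and the projection $X_0 \to Y$ is a composition of
blowups over $(0,0)$ and $(\infty,\infty)$. Since the latter point is blown up, there is a
birational morphism $X_0 \to \PP^2$ which is the identity in the affine coordinates
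$(x,y)$. We denote by $\rho_0$ the Picard number of $X_0$ and put $M:=\rho_0$. Thus $M$ exceeds
the number of blowups in $X_0 \to Y$.

Next we define the involutions. For $t=(t_1,t_2,t_3,t_4)$, put
$t(y):=\sum_{\nu=1}^4 t_\nu y^\nu$ and consider the congruence
\begin{equation} \label{eqn:pade}
U(y) \equiv t(y)\, V(y) \pmod{y^5-x}
\end{equation}
for polynomials $U=\sum U_\nu y^\nu$ and $V=\sum V_\nu y^\nu$ of degree at most two. It determines
$U$ from $V$, and imposes on $V$ the two equations
\[
t_3V_0+t_2V_1+t_1V_2=0, \qquad t_4V_0+t_3V_1+t_2V_2=0.
\]
From now on, $(U,V)$ denotes the solution given by the minors of this system:
\begin{equation} \label{eqn:UV}
\begin{array}{lll}
V_0=t_2^2-t_1t_3, & V_1=t_1t_4-t_2t_3, & V_2=t_3^2-t_2t_4, \\[1mm]
U_0=x(t_4V_1+t_3V_2), \quad & U_1=t_1V_0+xt_4V_2, \quad & U_2=t_2V_0+t_1V_1.
\end{array}
\end{equation}
Either $(U,V)$ is zero or it spans the space of solutions. We have
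\begin{equation} \label{eqn:bez}
U(y)V(y')-U(y')V(y)=(y-y')\big(Ayy'+B(y+y')+C\big),
\end{equation}
where $A=U_2V_1-U_1V_2$, $B=U_2V_0-U_0V_2$ and $C=U_1V_0-U_0V_1$. The polynomial
\[
\Delta(x,t):=B^2-AC
\]
is the resultant of the binary quadratic forms $U$ and $V$, and is homogeneous of
degree ten in $t$. When $\Delta \neq 0$, the function $U/V$ has degree two and its deck
involution is $y \mapsto -(By+C)/(Ay+B)$. For $t=(0,1,0,0)$ we have $U/V=y^2$ and $\Delta=1$.

\begin{lemma} \label{lem:res}
Fix $x \in \overline{K}^\times$. Then we have the following.
\begin{enumerate}
\item The polynomial $\Delta(x,\cdot)$ is nonzero and squarefree.
\item If $\Delta(x,t)=0$, then $Ay^2+2By+C=c\,(y-r)^2$ for some $c$ and some $r$ with $r^5=x$.
\end{enumerate}
\end{lemma}
{\it Proof}.
Adding a constant term to $t(y)$ changes $U$ by a multiple of $V$ and does not change
$A$, $B$, $C$. So we allow a constant term, and take as coordinates the values
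$w_i=t(r_i)$ at the five distinct roots $r_i$ of $y^5=x$. Let $\delta_i$ be the determinant of the
$4 \times 4$ matrix with rows $(1,r_j,w_j,r_jw_j)$, $j \neq i$. It is a quadratic form without
square terms in the four variables $w_j$, and the coefficient of $w_jw_l$ is
$\pm(r_j-r_l)(r_{j'}-r_{l'}) \neq 0$, where $j',l'$ are the two other indices different from $i$.
In a product of two linear forms without square terms, the factors involve disjoint
sets of variables, so some product $w_jw_l$ would be missing. Hence $\delta_i$ is
irreducible. The $\delta_i$ are pairwise non-proportional, since they involve different
variables.

If $\delta_i=0$, there is a nonzero pair $(P,Q)$ of polynomials of degree at most one with
$P(r_j)=w_jQ(r_j)$ for $j \neq i$. Then $(y-r_i)(P,Q)$ solves (\ref{eqn:pade}), and so $(U,V)$ is a
constant multiple of it. By (\ref{eqn:bez}) we obtain
\begin{equation} \label{eqn:degen}
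Ayy'+B(y+y')+C=c\,(y-r_i)(y'-r_i)
\end{equation}
for some $c$, and in particular $\Delta=0$. Thus every $\delta_i$ divides $\Delta$. As $\Delta$ is nonzero of
degree ten, it is a constant multiple of $\delta_1 \cdots \delta_5$. This proves (1), and (2) follows
from (\ref{eqn:degen}).
\eop

Now we let $t$ depend on $x$. For $t \in K(x)^4$, put $\Delta_t(x):=\Delta(x,t(x))$, and when
$\Delta_t \neq 0$ define the birational involution
\[
\sigma_t(x,y):=\Big(x,\,-\frac{By+C}{Ay+B}\Big).
\]
It does not change when $t$ is multiplied by an element of $K(x)^\times$.

\begin{definition} \label{def:adm}
A quadruple $t \in K[x]^4$ is {\sl normalized of degree $d$} if $d>M$ and
\begin{itemize}
\item $t_2$ has degree $d$ and $t_2(0) \neq 0$,
\item $t_1,t_3,t_4$ are divisible by $x^M$ and have degree at most $d-M$.
\end{itemize}
It is {\sl admissible} if, in addition, all roots of $\Delta_t$ are simple.
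\end{definition}

If $t$ is normalized, then (\ref{eqn:UV}) shows that $(U/t_2^3,V/t_2^2)$ is congruent to
$(y^2,1)$ modulo $x^M$ at $x=0$, and modulo $x^{-M}$ at $x=\infty$. Hence $\Delta_t(0) \neq 0$ and
$\deg \Delta_t=10d$. Moreover, $\sigma_t$ is regular along these two fibers and agrees there with
$\iota$ modulo $x^M$ and $x^{-M}$ respectively.

\begin{lemma} \label{lem:generic}
Let $t$ be normalized of degree $d$. Let $g \in K[x]$ be a nonzero multiple of $x^M$ with
$\deg g<d-M$, and assume that $g$ and $\Delta_t$ have no common root. Then
$t+g \cdot (\tau+\tau' x)$ is admissible for all $(\tau,\tau') \in K^4 \times K^4$ outside a proper Zariski
closed subset.
\end{lemma}
{\it Proof}.
The quadruple $\tilde{t}=t+g \cdot (\tau+\tau'x)$ is normalized, and $\Delta_{\tilde{t}}$ does not vanish at the
roots of $g$. Fix $x$ with $g(x) \neq 0$. The map sending $(\tau,\tau')$ to the value $s$ and the
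derivative $s'$ of $\tilde{t}$ at $x$ is an affine isomorphism of $\overline{K}^8$. The point $x$ is a
multiple root of $\Delta_{\tilde{t}}$ exactly when
\[
\Delta(x,s)=0, \qquad \partial_x \Delta(x,s)+\nabla_t \Delta(x,s) \cdot s'=0.
\]
By Lemma \ref{lem:res}, the locus $\Delta=\nabla_t\Delta=0$ has codimension at least two in the
space of $s$. Away from it, the second equation is a nontrivial condition on $s'$.
So the solutions form a set of dimension at most six. Letting $x$ vary, we see that
the parameters for which $\tilde{t}$ is not admissible form a constructible set of dimension
at most seven.
\eop

\begin{proposition} \label{pro:auto}
Let $t$ be admissible of degree $d$. Then there is a blowup $X_t \to X_0$ of $10d$ distinct
points of $D$ on which $h$ and $\sigma_t$ lift to automorphisms. Their actions on
$\Pic(X_t)=\Pic(X_0) \oplus \ZZ^{10d}$ depend only on $d$, and $\lambda(h \circ \sigma_t)>1$.
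\end{proposition}
{\it Proof}.
Let $x_0$ be a root of $\Delta_t$. As it is simple, $A$, $B$, $C$ do not all vanish at $x_0$. By
Lemma \ref{lem:res}, we have $A(x_0) \neq 0$, and the point $P=(x_0,-B(x_0)/A(x_0))$ lies on
$D$. We let $X_t$ be the blowup of these $10d$ points. They are fixed by $h$, so $h$ lifts
to $X_t$.

Near the fiber over $x_0$, we use the local coordinate $s=\Delta_t/A^2$ on the base and the
coordinate $z=y+B/A$ on the fibers. Then $\sigma_t(s,z)=(s,s/z)$, and $P$ is the origin. The
blowup of $P$ is the surface $\{zz'=s\}$ with $z,z' \in \PP^1$, on which $\sigma_t$ exchanges $z$ and
$z'$. Thus $\sigma_t$ is regular there, and exchanges the exceptional curve with the strict
transform of the fiber. Near the fibers over $0$ and $\infty$, Lemma \ref{lem:lift} applied to
$\iota \circ \sigma_t$ shows that $\sigma_t$ lifts to $X_0$ and acts on the components of these fibers as
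$\iota$ does. Along all other fibers $\sigma_t$ is regular on $Y$. So $\sigma_t$ is an automorphism of $X_t$.

Let $\Phi$ be the class of a fiber of $x$, and let $E_1,\dots,E_{10d}$ be the new exceptional
classes. The map $h^*$ fixes each $E_i$ and acts on $\Pic(X_0)$ as before. We claim that
\begin{equation} \label{eqn:action}
\sigma_t^*E_i=\Phi-E_i, \qquad
\sigma_t^*v=\iota^*v+(v,\Phi)\Big(5d\,\Phi-\sum_i E_i\Big) \quad (v \in \Pic(X_0)).
\end{equation}
The first formula has been shown above, and it gives $(\sigma_t^*v,E_i)=(v,\Phi)$. So
$\sigma_t^*v=v'-(v,\Phi)\sum E_i$ with $v' \in \Pic(X_0)$. The class $v'-\iota^*v$ is orthogonal to all
fiber components of $X_0$, and thus equals $c(v)\Phi$ for a linear form $c$. Comparing
self-intersections, we get $2c(v)(v,\Phi)=10d\,(v,\Phi)^2$, which proves the claim.

Finally, $h_1$ has degree ten on a general fiber, so $(h^*\Phi,\Phi)=10$. By
(\ref{eqn:action}), the trace of $h^*\sigma_t^*$ is
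\[
\mathrm{tr}\big(h^*\iota^*|_{\Pic(X_0)}\big)+50d-10d \ \ge\ 40d-\rho_0,
\]
where we use that $G$ is finite. Since $d>M=\rho_0$, this exceeds the rank $\rho_0+10d$ of
$\Pic(X_t)$. Hence some eigenvalue has modulus greater than one.
\eop

\section{Reduction of Return Maps} \label{sec:red}

The aim of this section is to show that rescaled return maps of $h \circ \sigma_t$ can be given
arbitrary reductions. Let $R$ satisfy (\ref{eqn:hyp}) and fix $m \ge 1$. We choose an odd
integer $\ell>2m$ invertible in $k$ and a primitive $\ell$-th root of unity $\zeta \in R$. Then $\gamma$
and $1-\gamma^2$ are units.

A point of $R^2$ is called {\sl good} if the functions $x$, $y$, $x \pm y^5$, $\gamma x+y^5$ and
$\partial_y h_1$ take unit values there. At such a point
$\partial_x h_1=(1-\gamma^2)y^{10}/(\gamma x+y^5)^2$ is also a unit. Fix $z_*=(x_*,y_*)$ such that
$h^\nu(z_*)$ is good for $0 \le \nu<2m$, which holds when the residue of $z_*$ is general. On
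the line $y=y_*$, the reduction of $h$ is a M\"obius map of order $\ell$ fixing $\pm y_*^5$. So the
first coordinates of these $2m$ points have distinct residues.

\begin{lemma} \label{lem:cycle}
For every $n \ge 3$, there are $x_{ij},y_{ij} \in R$, with $1 \le i \le m$ and $j \in \ZZ/n\ZZ$, such
that the points $z_{ij}:=(x_{ij},y_{i,j-1})$ and $z'_{ij}:=(x_{ij},y_{ij})$ satisfy the following.
\begin{enumerate}
\item $z'_{in}=h^{2i-2}(z_*)$, each $z'_{ij}$ is good, and $h(z'_{ij})=z_{i,j+1}$.
\item The residues of the $mn$ elements $x_{ij}$ are nonzero and distinct.
\item $y_{ij}-y_{i,j-1}$, $x_{ij}-y_{ij}^5$ and $x_{ij}-y_{i,j-1}^5$ are units.
\end{enumerate}
If $R$ contains $k$, all these points, including $z_*$, can be taken in $k^2$.
\end{lemma}
{\it Proof}.
Condition (1) prescribes $x_{in}$, $x_{i1}$ and $y_{in}=y_*$. We choose $x_{i2},\dots,x_{i,n-1}$
with general residues, so that (2) holds. The equation $h_1(x,y)=x'$ reads
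\begin{equation} \label{eqn:quad}
\gamma\, y^{10}+(x-x')\,y^5-\gamma\, xx'=0.
\end{equation}
For $1 \le j<n$ and $(x,x')=(x_{ij},x_{i,j+1})$, at least one of $x,x'$ has a general residue.
So $(x-x')^2+4\gamma^2xx'$ is a unit, and the reduction of (\ref{eqn:quad}) has ten distinct
nonzero roots. They lift to $R$ by (\ref{eqn:hyp}). We choose a root $y_{ij}$ successively for
$j=1,\dots,n-1$, with residue different from those of $y_{i,j-1}$ and $y_*$.

Modulo $\ep$, a root satisfies $\gamma x+y^5 \neq 0$, since otherwise (\ref{eqn:quad}) would give
$(1-\gamma^2)\,xy^5=0$. As the root is simple, implicit differentiation gives $\partial_yh_1 \neq 0$.
By (2), neither $z'_{ij}$ nor its image is a fixed point of $h$ modulo $\ep$, so neither lies on
$x=\pm y^5$. This proves (1) and (3).
\eop

For the moment we fix $i$ and drop it from the notation. Let $\alpha_j$ and $\beta_j$ be the
values of $\partial_xh_1$ and $\partial_yh_1$ at $z'_j$, which are units. We define affine maps
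\begin{equation} \label{eqn:chart}
L_j(\xi,\eta):=z_j+\ep\Big(\xi,\,\frac{\xi-\alpha_{j-1}\eta}{\beta_{j-1}}\Big), \qquad
L'_j(\xi,\eta):=z'_j+\ep\Big(\xi,\,\frac{\eta-\alpha_j\xi}{\beta_j}\Big).
\end{equation}
Note that $L_1$ does not depend on $n$. Taylor's formula at $z'_j$ gives
\[
h\big(L'_j(\xi,\eta)\big) \equiv z_{j+1}+\ep\Big(\eta,\,\frac{\eta-\alpha_j\xi}{\beta_j}\Big)=L_{j+1}(\eta,\xi)
\pmod{\ep^2\mathcal{O}}.
\]
Therefore
\begin{equation} \label{eqn:swap}
L_{j+1}^{-1} \circ h \circ L'_j \ \text{ reduces to the swap.}
\end{equation}
We identify $K(x)$ with $K(\xi)$ by $x=x_j+\ep\xi$, and denote by $\val_j$ the valuation of $K(x)$
corresponding to the Gauss valuation.

\begin{lemma} \label{lem:local}
For any elementary map $e$ over $k$, there is $t^{(j)} \in K(x)^4$ with the following
property. If $t \in K(x)^4$ satisfies $\val_j(t_\nu-t^{(j)}_\nu) \ge 2$ for all $\nu$, then
$L_{j+1}^{-1} \circ h \circ \sigma_t \circ L_j$ reduces to $e$.
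\end{lemma}
{\it Proof}.
Lift the coefficients of $e$ in (\ref{eqn:elem}) to $a,b \in K(\xi) \cap \mathcal{O}$, and put
\begin{equation} \label{eqn:data}
y^-:=y_{j-1}+\frac{\ep\,\xi}{\beta_{j-1}}, \qquad
y^+:=y_j+\frac{\ep\,(b-\alpha_j\xi)}{\beta_j}, \qquad
\kappa:=-\frac{\beta_{j-1}\,a}{\alpha_{j-1}\beta_j}.
\end{equation}
By Lemma \ref{lem:cycle}, the elements $\kappa$, $y^+-y^-$ and $x-(y^\pm)^5$ are units of $\mathcal{O}$.
Consider the function of degree two
\[
\psi(y):=\frac{1}{\kappa\,(y-y^-)}+\frac{1}{y-y^+}.
\]
Its deck involution exchanges the poles $y^\pm$ and has derivative $\kappa$ at $y^-$. So it is
\begin{equation} \label{eqn:deck}
s(y)=y^++\frac{\kappa\,(y-y^-)}{1+c\,(y-y^-)}, \qquad c:=-\frac{1+\kappa}{y^+-y^-} \in \mathcal{O}.
\end{equation}
Put $\omega^-:=1/(\kappa\,(x-(y^-)^5))$ and $\omega^+:=1/(x-(y^+)^5)$. Modulo $y^5-x$, we have
$\psi \equiv \sum_{\nu=0}^4 t^{(j)}_\nu y^\nu$ with
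\begin{equation} \label{eqn:tj}
t^{(j)}_\nu:=\omega^-(y^-)^{4-\nu}+\omega^+(y^+)^{4-\nu} \in \mathcal{O}.
\end{equation}
We let $t^{(j)}$ consist of the terms with $\nu \ge 1$. For this quadruple,
$V_2=-\omega^-\omega^+(y^+-y^-)^2$ is a unit. Hence $(U,V)$ spans the solutions of
(\ref{eqn:pade}), and so
\[
V=V_2\,(y-y^-)(y-y^+), \qquad U=\big(\psi-t^{(j)}_0\big)V.
\]
Consequently $\Delta=V_2^2\,U(y^-)U(y^+)=-V_2^4(y^+-y^-)^2/\kappa$ is a unit, and
$\sigma_{t^{(j)}}(x,y)=(x,s(y))$. Moreover $Ay^-+B$ is a unit, because
$By^-+C=-y^+(Ay^-+B)$ and $\Delta=B(Ay^-+B)-A(By^-+C)$.

Now let $t$ be as in the statement. Its coefficients $A$, $B$, $C$ are congruent to those of
$t^{(j)}$ modulo $\ep^2\mathcal{O}$. The second coordinate of $L_j(\xi,\eta)$ is
$y=y^--\ep\,\alpha_{j-1}\eta/\beta_{j-1}$, at which $Ay+B$ is a unit. So, modulo $\ep^2\mathcal{O}$, the second
coordinate of $\sigma_t(L_j(\xi,\eta))$ is
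\[
s(y) \equiv y^++\kappa\,(y-y^-)=y_j+\ep\,\frac{a\eta+b-\alpha_j\xi}{\beta_j}.
\]
This means that $(L'_j)^{-1} \circ \sigma_t \circ L_j$ has the same residue as $(\xi,a\eta+b)$. The lemma
follows from (\ref{eqn:swap}) and Lemma \ref{lem:comp}.
\eop

We now restore the index $i$, and write $L_{ij}$ and $\val_{ij}$.

\begin{proposition} \label{pro:return}
For any $\varphi_1,\dots,\varphi_m \in \Bir(\PP^2_k)$, there are an admissible $t \in K[x]^4$ and an integer
$n \ge 3$ such that
\[
L_{i1}^{-1} \circ (h \circ \sigma_t)^n \circ L_{i1} \ \text{ reduces to } \ \varphi_i \qquad (i=1,\dots,m).
\]
\end{proposition}
{\it Proof}.
By Lemma \ref{lem:gen}, we can write $\varphi_i=e_{in} \circ \cdots \circ e_{i1}$ with elementary maps $e_{ij}$ and
a common $n \ge 3$. Take the points of Lemma \ref{lem:cycle} for this $n$, and let $t^{(ij)}$ be
given by Lemma \ref{lem:local} for $e_{ij}$.

The valuations $\val_{ij}$ are pairwise inequivalent, since $x-x_{ij}$ has positive value
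for $\val_{ij}$ and value zero for the others. They are nontrivial on $K$, and hence
inequivalent to the orders of vanishing at $x=0$ and $x=\infty$. By weak approximation,
there is $\hat{t} \in K(x)^4$ such that $\val_{ij}(\hat{t}_\nu-t^{(ij)}_\nu) \ge 2$ for all $i,j,\nu$, and such that
$\hat{t}-(0,1,0,0)$ vanishes to order at least $M$ at $0$ and at $\infty$.

Let $q \in K[x]$ be a common denominator of $\hat{t}$ with $q(0) \neq 0$ and degree $d>2M$. Then
$q\hat{t}$ is normalized of degree $d$. For any $c$, the set $\ep^cR^8$ is Zariski dense. So Lemma
\ref{lem:generic} provides $\tau,\tau' \in \ep^cR^4$ such that
\[
t:=q\hat{t}+x^M(\tau+\tau'x)
\]
is admissible. If $c$ is large, then $t/q$ still satisfies $\val_{ij}(t_\nu/q-t^{(ij)}_\nu) \ge 2$. Since
$\sigma_t=\sigma_{t/q}$, Lemma \ref{lem:local} shows that $L_{i,j+1}^{-1} \circ h \circ \sigma_t \circ L_{ij}$ reduces to $e_{ij}$.
Composing over $j=1,\dots,n$, we obtain the proposition.
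\eop

\section{Specialization} \label{sec:spec}

We can now establish the general form of our main result, and derive the first three
theorems of the introduction.

\begin{theorem} \label{thm:dvr}
Let $R$ satisfy $(\ref{eqn:hyp})$, and let $f_1,\dots,f_m \in \Bir(\PP^2_k)$. Then there are birational
maps $F_1,\dots,F_m$ over $K$ and a blowup $X \to \PP^2$ over $\overline{K}$ such that each $F_i$ reduces
to $f_i$ and lifts to an automorphism of $X$ with $\lambda(F_i)>1$.
\end{theorem}
{\it Proof}.
The map $h^{2i-2}$ sends $z_{11}=h(z_*)$ to $z_{i1}$ through good points. So
$g_i:=L_{i1}^{-1} \circ h^{2i-2} \circ L_{11}$ reduces to an invertible linear map $\overline{g}_i$, which does not
depend on $n$. We apply Proposition \ref{pro:return} to $\varphi_i:=\overline{g}_i \circ f_i \circ \overline{g}_i^{\,-1}$ and put
\begin{equation} \label{eqn:Fi}
F_i:=L_{11}^{-1} \circ h^{2-2i} \circ (h \circ \sigma_t)^n \circ h^{2i-2} \circ L_{11}.
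\end{equation}
This is the conjugate by $g_i$ of $L_{i1}^{-1} \circ (h \circ \sigma_t)^n \circ L_{i1}$, and so it reduces to $f_i$ by
Lemma \ref{lem:comp}. Let $X \to \PP^2$ be the morphism $X_t \to X_0 \to \PP^2$ followed by the
linear map $L_{11}^{-1}$. By Proposition \ref{pro:auto}, each $F_i$ lifts to an automorphism of
$X$, and $\lambda(F_i)=\lambda(h \circ \sigma_t)^n>1$.
\eop

\noindent
{\it Proof of Theorem \ref{thm:main1}}.
Let $R$ be the local ring of $\CC[\ep]$ at $0$. Write each $F_i$ in (\ref{eqn:Fi}) as a triple of forms
with coefficients in $\CC[\ep]$, not all divisible by $\ep$. At $\ep=0$ the triple defines $f_i$. For all
but finitely many $\ep \in \CC$, the quadruple $t$ specializes to an admissible quadruple over
$\CC$, and the triple defines the map (\ref{eqn:Fi}) formed from this quadruple. For such
$\ep$, Proposition \ref{pro:auto} gives the surface $X_\ep$ and the positivity of the entropy.
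\eop

\noindent
{\it Proof of Theorem \ref{thm:main3}}.
Let $R \subset \overline{\mathbb{Q}}$ be a strict henselization of $\ZZ_{(p)}$. It satisfies (\ref{eqn:hyp}) with
$k=\overline{\mathbb{F}}_p$, and the maps given by Theorem \ref{thm:dvr} have finitely many coefficients.
\eop

\noindent
{\it Proof of Theorem \ref{thm:main2}}.
The birational maps of a given degree, represented by triples of coprime forms, make
up a quasi-projective variety (see \cite{BF}). Let $S_1,\dots,S_m$ be the irreducible
components of these varieties in degrees $1,\dots,e$. Let $k$ be an algebraic closure of
the function field of $S_1 \times \cdots \times S_m$, and let $\varphi_i \in \Bir(\PP^2_k)$ be the generic point of $S_i$.
We apply Proposition \ref{pro:return} to the local ring of $k[\ep]$ at $0$, and put
\[
H_i:=L_{i1}^{-1} \circ (h \circ \sigma_t)^n \circ L_{i1}.
\]
All the data are defined over $\CC(S)(\ep)$ for some irreducible variety $S$ dominating
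every $S_i$. On a dense open subset $\Omega \subset S \times \CC$, they specialize to an admissible
quadruple of a fixed degree $d$ and to invertible affine maps. By Proposition
\ref{pro:auto}, all specializations of all the $H_i$ at points of $\Omega$ realize one element
$w \in W_N$, and its spectral radius is greater than one.

Fix $i$, and represent $H_i$ by a triple of forms whose reduction modulo $\ep$ is nonzero.
After shrinking $\Omega$, this gives a morphism from $\Omega$ to a projective space of triples.
Let $Z$ be the Zariski closure of its image. The reduction of the triple is a form times
the triple of $\varphi_i$. Letting $\ep$ tend to zero, we see that for all $f$ in a dense subset of
$S_i$, there is a nonzero form $P$ with $P \cdot f \in Z$. Since $P$ ranges over a projective space,
the existence of such a form is a closed condition on $f$. Hence it holds for every
$f \in S_i$.

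The image of $\Omega$ contains a dense open subset of $Z$. So through the point $P \cdot f$ there is
an irreducible curve in $Z$ all but finitely many of whose points lie in this image. A
suitable open subset of its normalization parametrizes the required family.
\eop

\begin{remark} \label{rem:jump}
For each $e \ge 2$, there is a nonempty Euclidean open set of maps of degree $e$ none of
which is regularizable. So Theorem \ref{thm:main1} fails if the degree is required to be
constant. Indeed, take $g$ of degree $e$, and an affine chart containing the indeterminacy
points of $g^{-1}$, a closed ball $\mathcal{B}$ on which $g$ is holomorphic, and $g(\mathcal{B})$. Compose $g$
with a strong contraction towards the center of $\mathcal{B}$. The resulting map $f$ sends $\mathcal{B}$
into its interior, and the indeterminacy points of $f^{-1}$ lie in this interior. These
properties persist for nearby maps of degree $e$. They imply $\deg f^n=e^n$ (see
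\cite{DF}), whereas the dynamical degree of an automorphism is an algebraic unit.
\end{remark}

\section{Realization of Jets} \label{sec:jet}

In this section we work over $\CC$ and prove Theorem \ref{thm:main4}. Let $J$ be the
connected algebraic group of $r$-jets of biholomorphic germs $(\CC^2,0) \to (\CC^2,0)$. Let
$\mathcal{E}$ be the irreducible variety of pairs $(a,b)$ of polynomials of degree at most $r$ with
$a(0) \neq 0$ and $b(0)=0$. Each pair defines an elementary map (\ref{eqn:elem}), and hence
an element of $J$.

\begin{lemma} \label{lem:jetgen}
For some $n_0 \ge 2$, the composition map $\mathcal{E}^{n_0} \to J$ is surjective.
\end{lemma}
{\it Proof}.
The jets of the maps $(\xi,a\eta+b)$ form a closed connected subgroup $J_1$ of $J$. Let $J_2$ be
its conjugate by the swap. The subgroup $J'$ generated by $J_1$ and $J_2$ is closed, and is a
finite product of copies of $J_1$ and $J_2$ (see \cite{Bo}, Proposition 2.2). Every element of
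$J_1$ or $J_2$ is a product of two elementary jets, so it suffices to prove $J'=J$.

The Lie algebra of $J'$ contains $\xi^i\partial_\eta$ and $\xi^{i-1}\eta\,\partial_\eta$ for $1 \le i \le r$, as well as their
images under the swap. In particular, it contains $\mathfrak{gl}_2$. The homogeneous vector fields of
degree $i$ form the sum of two non-isomorphic irreducible $\mathfrak{gl}_2$-modules, namely the
divergence-free fields and the multiples of the Euler field. The first one contains
$\xi^i\partial_\eta$, while $\xi^{i-1}\eta\,\partial_\eta$ has nonzero divergence. Hence $J'$ has the same Lie algebra as $J$.
\eop

\noindent
{\it Proof of Theorem \ref{thm:main4}}.
Take the points $z_j,z'_j \in \CC^2$ of Lemma \ref{lem:cycle} with $m=1$ and $n=2n_0$. We now regard
$\ep$ as a complex number. For $\ep \neq 0$ and $(a_j,b_j) \in \mathcal{E}$, formulas (\ref{eqn:data}) and
(\ref{eqn:tj}) define a quadruple $t^{(j)}$ of rational functions of $x$. It is regular at $x_j$ and
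satisfies $\Delta_{t^{(j)}}(x_j) \neq 0$, and the involution $\sigma_{t^{(j)}}$ sends $z_j$ to $z'_j$. Let
$\theta_j(\ep;a_j,b_j) \in J$ be the jet of
\[
L_{j+1}^{-1} \circ h \circ \sigma_{t^{(j)}} \circ L_j.
\]
By (\ref{eqn:deck}) and the computations for (\ref{eqn:swap}) and Lemma \ref{lem:local}, the map
$\theta_j$ extends regularly to $\ep=0$, where it is the jet of the elementary map defined by
$(a_j,b_j)$.

By Lemma \ref{lem:jetgen}, at $\ep=0$ each of the two morphisms
\[
\Theta_1:=\theta_{n_0} \circ \cdots \circ \theta_1 : \mathcal{E}^{n_0} \to J, \qquad
\Theta_2:=\theta_{n} \circ \cdots \circ \theta_{n_0+1} : \mathcal{E}^{n_0} \to J
\]
is a submersion at some point. We fix a small $\ep \neq 0$ for which this is still true. Then
the images $I_1$ and $I_2$ of these morphisms contain dense Zariski open subsets of $J$. So
$I_1$ meets $I_2^{-1}g$, where $g$ also denotes the given jet. Hence we can choose the pairs
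$(a_j,b_j)$ so that $\theta_n \circ \cdots \circ \theta_1=g$.

By weak approximation, there is $\hat{t} \in \CC(x)^4$ such that $\hat{t}-t^{(j)}$ vanishes to order at least
$r+1$ at $x_j$ for every $j$, and $\hat{t}-(0,1,0,0)$ vanishes to order at least $M$ at $0$ and $\infty$. Let $q$
be a common denominator of $\hat{t}$ of large degree which does not vanish at $0,x_1,\dots,x_n$.
We apply Lemma \ref{lem:generic} to $q\hat{t}$ and the polynomial $x^M\prod_j(x-x_j)^{r+1}$. This gives
an admissible $t$ such that $\sigma_t$ and $\sigma_{t^{(j)}}$ have the same $r$-jet at $z_j$ for every $j$.

Therefore $f:=L_1^{-1} \circ (h \circ \sigma_t)^n \circ L_1$ is holomorphic at $0$ and has the $r$-jet $g$. By
Proposition \ref{pro:auto}, it lifts to an automorphism of $X_t$ with positive entropy. The
centers of $X_t \to \PP^2$ lie over the line at infinity and the curve $x=y^5$, and so they are
away from $z_1=L_1(0)$.
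\eop

\end{document}
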